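# Interacting lozenge tilings, curved limit shapes and the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random lozenge tilings whose tiles interact monotonically, so that Kasteleyn's determinants are not available. The tilings carry generic volume weights and fluctuate around a macroscopically curved limit shape, in a polygon with a soft boundary. We prove that, wherever the model is thermodynamically regular, the height fluctuations converge to the Gaussian free field whose stiffness at each point is the Hessian of the surface tension. Regularity holds for convex Kac interactions of any strength and arbitrarily slowly growing range. The proof uses neither an exact formula for correlations nor a small parameter. It combines lattice translations, the FKG inequality and Diophantine approximation.

## 1. Introduction and main results

This paper concerns the fluctuations of lozenge tilings around a curved limit shape, in a region that need not be convex, when the tiling is not a determinantal process.

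Kenyon and Okounkov [KO] predicted that these fluctuations form a Gaussian free field whose geometry is dictated by the limit shape. The known proofs rest on exact formulas; see Kenyon [K], Petrov [P] and Bufetov–Gorin [BG]. Adler, Johansson and van Moerbeke [AJvM] computed the kernel of a hexagon with cuts on two opposite sides, starting from a volume-weighted measure on skew Young tableaux, and raised the question of the free field for such shapes. Borot, Gorin and Guionnet [BGG] developed an approach through discrete β-ensembles. Huang [H] has recently proved the prediction for uniform tilings of a general class of simply connected polygons, by approximating the inverse Kasteleyn matrix.

The prediction itself involves only the surface tension, and is expected to survive interactions between the tiles. Outside the determinantal class, the free field has been obtained for:

- weakly interacting dimers [GMT];
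- the high-temperature discrete Gaussian model [BPR];
- the six-vertex model [DKLM, ADHLM, O1];
- Lipschitz heights on the triangular lattice [O2];
- certain Ising interfaces [LL].

To our knowledge these results all concern surfaces that are flat on the macroscopic scale. Here the slope, and with it the stiffness, varies across the region.

**The tilings.** A lozenge tiling is encoded by a height function $\varphi:\mathbb Z^2\to\mathbb Z$ whose increments along $e_1$, $e_2$ and $e_1+e_2$ lie in $\{0,1\}$. The non-extreme slopes form the triangle $\Delta=\{p_1,p_2>0,\ p_1+p_2<1\}$. Fix $u\in\Delta$ and set $u_N=\lfloor Nu\rfloor/N$. We consider all $\varphi$ for which
$$h(x)=\varphi(x)-u_N\cdot x$$
is $N$-periodic; the additive constant is not fixed. A function on $\mathbb T=\mathbb R^2/\mathbb Z^2$ is evaluated at the site $x$ through $x/N$. We write $\langle\psi,\zeta\rangle=N^{-2}\sum_x\psi\zeta$, with norm $\|\cdot\|_2$, and use the same notation in $L^2(\mathbb T)$.

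**The interaction.** The energy is $H=H_0+H_1$, where
$$H_0=\sum_xV(\varphi(x+\cdot)),\qquad H_1=\frac1{\ell^2}\sum_x\sum_{|e|_\infty\le\ell}W\Big(\frac e\ell,\frac{\varphi(x+e)-\varphi(x)}\ell\Big).$$
The function $V$ depends on finitely many height differences and is *submodular*:
$$V(\varphi\vee\varphi')+V(\varphi\wedge\varphi')\le V(\varphi)+V(\varphi').$$
In the Kac term $H_1$, the function $W(e,s)$ is smooth and convex in $s$. The range $\ell=\ell_N$ is any sequence with $\ell\to\infty$ and $\ell=o(N)$. Either term may vanish. If $\sigma_0$ is the surface tension of $H_0$, that of $H$ is
$$\sigma(p)=\sigma_0(p)+\sigma_1(p),\qquad\sigma_1(p)=\int_{[-1,1]^2}W(e,p\cdot e)\,de .$$

**Definition 1.1.** The model is *regular* on an open set $O\subset\Delta$ if the following hold.

- (R1) $\sigma\in C^4(O)$ and $D^2\sigma>0$ on $O$.
- (R2) Either $\partial_s^2W>0$, or for each slope in $O$ exactly one translation-invariant measure minimizes the specific free energy of $H_0$.

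**The region and the limit shape.** Let $\Omega\subset\mathbb T$ be a polygon, or any Lipschitz domain with $\overline\Omega\ne\mathbb T$. A function $b\in C^4(\mathbb T)$ is *admissible* if its slope map $p=u+\nabla b$ has three properties:

- it takes values in $O$;
- it is injective on $\overline\Omega$;
- every point of $p(\overline\Omega)$ is a regular value of $p$.

This is an open condition. An example is $b=\alpha(\cos2\pi x_1+\cos2\pi x_2)$, with any $\alpha\neq0$ that keeps the slopes in $O$ and any $\overline\Omega\subset(-\frac14,\frac14)^2$.

We take a generic shape
$$b=b_0+\sum_{j\ge1}a_jb_j .$$
Here the $b_j$, $j\geq1$, are smooth, span a dense subspace of $C^2(\mathbb T)$, and satisfy $\sum\|b_j\|_{C^4}<\infty$. The $a_j$ are independent and uniform on $[-1,1]$. We assume that every realization is admissible, as is the case when $b_0$ is admissible and the $b_j$ are small. The symbols $\mathbf P,\mathbf E$ refer to $a=(a_j)$.

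**The measure.** Fix a smooth $\tau\ge0$ whose zero set is $\overline\Omega$, and put $t=\kappa\tau$ with $\kappa\ge1$. Given $a$, set
$$f=-\operatorname{div}\big(\nabla\sigma(p)\big),\qquad\mathbb P(\varphi)\propto\exp\Big(-H(\varphi)+N\langle f,h\rangle-\tfrac12\langle t,(h-Nb)^2\rangle\Big).\tag{1.1}$$
Inside $\Omega$ this is $e^{-H}\prod_xq_x^{\varphi(x)}$ with $q_x=e^{f(x/N)/N}$, a position-dependent version of the volume weight in [AJvM]. The choice of $f$ makes $b$ the limit shape. The last term is a wall, which imposes the boundary values as $\kappa\to\infty$.

Put
$$A(x)=D^2\sigma(p(x)),$$
and let $G_\Omega$ be the Dirichlet Green operator of $-\operatorname{div}A\nabla$ on $\Omega$.

**Theorem 1.2.** *Suppose that the model is regular on $O$. Then for all $\psi\in C_c(\Omega)$ and $\delta>0$,*
$$\lim_{\kappa\to\infty}\limsup_{N\to\infty}\ \mathbf P\Big(\Big|\log\mathbb E\,e^{\langle h-\mathbb Eh,\psi\rangle}-\tfrac12\langle\psi,G_\Omega\psi\rangle\Big|>\delta\Big)=0 .$$

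Thus, for most weights, the unnormalized field $h-\mathbb Eh$ converges to the Gaussian field with covariance $G_\Omega$. The convergence holds for finite-dimensional distributions and for all moments.

**Corollary 1.3.** *The conclusion holds with $O=\Delta$, without further assumption on the model, in the following cases.*

*(i) $H_0=0$, and $W$ is any smooth function convex in $s$.*

*(ii) $H_0=\beta\sum_x|\varphi(x+e_1)-\varphi(x+e_2)|$ with $\beta>0$, and $\partial_s^2W>0$.*

Indeed, in (i) the function $\sigma_0$ is analytic with positive definite Hessian [CKP], and the minimizers are unique [S]. In (ii), $H_0$ is the five-vertex model with corner weight $e^\beta>1$, whose surface tension is explicit and analytic in $\Delta$ [dGKW].

For uniform tilings $\det A=\pi^2$, and $G_\Omega$ is the covariance predicted in [KO]. With interactions, $\det A$ generally varies with $x$, as one sees by taking $W=s^2$ in (i). The limit then has a varying amplitude as well as a varying conformal structure.

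**What remains open.** For a general interaction of fixed finite range, we do not verify (R1) and (R2). In that case Theorem 1.2 reduces the fluctuation problem to these two thermodynamic properties. We also do not treat a single prescribed weight, a hard boundary, or frozen regions. In particular, Theorem 1.2 does not contain the result of [H].

**The method.** Translating a tiling by $m\in\mathbb Z^2$ and raising it by $k\in\mathbb Z$ moves the height by $m\cdot p(x)+k$. Since the shape is curved, this is a non-constant displacement of the same size as the fluctuations. Its entropy cost is exactly the one predicted by the free field. The FKG inequality propagates this fact to maxima and minima of such displacements, and an arithmetic argument then reaches every smooth function of the slope.

Several ingredients have precedents. The translation identity is analogous to Kohn's theorem [Ko]. Averaging over a field to control a susceptibility is familiar from Aizenman–Wehr [AW]. Taking maxima and minima of two surfaces is central to Sheffield's work [S]. Smoothing by Gaussian noise is the basic step of the Polchinski flow [BBD].

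**Outline.**

Section 2 derives the limit shape from the large deviation principle.

Section 3 shows that the covariance is correct on average over the weights.

Section 4 computes the entropy cost of a lattice translation.

Section 5 extends this to piecewise affine functions of the slope with integer coefficients.

Section 6 approximates smooth functions by combinations of such functions, each of small energy.

Section 7 passes from integer to real coefficients.

Section 8 uses the wall to separate distant points of equal slope, which completes the proof.

Until Section 8, $\kappa$ is fixed. We write
$$L=-\operatorname{div}A\nabla+t,\qquad G=L^{-1},\qquad(v,w)=\int\nabla v\cdot A\nabla w+tvw,\qquad\|w\|^2=(w,w).$$
The norm $\|\cdot\|$ is equivalent to that of $H^1(\mathbb T)$. To *tilt by $\chi$* means to multiply a measure by $e^{\langle h,\chi\rangle}$ and normalize.

## 2. The limit shape and the local statistics

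We use the following results of Sheffield [S] and Lammers–Tassy [LT], the latter in the generality of our $H_0$.

- The specific free energy $s(\mu)$ of a translation-invariant gradient measure $\mu$ is affine and lower semicontinuous. Its minimum at slope $p$ is $\sigma_0(p)$, and $\sigma_0$ is strictly convex in $\Delta$.
- On an $N\times N$ square with prescribed asymptotic boundary values, give each tiling the weight $e^{-H_0}$. The rescaled height and the profile $(\mu_x)$ of local statistics jointly satisfy a large deviation principle at speed $N^2$. The unnormalized rate is $\int s(\mu_x)\,dx$ if the $\mu_x$ are translation invariant and their slopes are the gradient of the height. Otherwise it is infinite.

For odd $r$, let $K_r$ denote averaging over the centered box of side $r$, and let $k_r$ be the kernel of $K_r^2$. Set
$$Q_r=\|h\|_2^2-\|K_rh\|_2^2=\tfrac12\sum_ek_r(e)\,\|h(\cdot+e)-h\|_2^2 .$$
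This is a submodular function of $\varphi$, with $0\le Q_r\le Cr^2$.

**Proposition 2.1.** *Fix $a$. Multiply (1.1) by $\exp(\langle h,\chi\rangle-\vartheta_NQ_{r_N})$, where $\chi$ is bounded and $0\le\vartheta_Nr_N^2\le N$. Then, as $N\to\infty$:*

*(i) $\mathbb E\|h/N-b\|_\infty\to0$. This quantity is bounded uniformly in $N$, $a$ and bounded $\chi$.*

*(ii) $\mathbb E\|K_{s_N}\nabla\varphi-p\|_2^2\to0$ whenever $s_N\to\infty$ and $s_N=o(N)$.*

*(iii) Under the second alternative in (R2), each fixed $Q_r$ converges in probability to a constant.*

*Proof.* The oscillation of $h$ is $O(N)$. Given $\nabla\varphi$, the additive constant is a discrete Gaussian with mean $O(N)$ and bounded variance. This gives the uniform bound and controls the tails of $\|h\|_\infty$ throughout.

Write $f=f_0+f_1$ with $f_i=-\operatorname{div}(\nabla\sigma_i(p))$. Let $\mathbb P_0$ be (1.1) with $H_0,f_0$ in place of $H,f$.

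For the large deviation upper bound, cut the torus open and sum over the $e^{O(N)}$ boundary data modulo constants. For the lower bound, prescribe the boundary values $\lfloor u_N\cdot x+Nb\rfloor$. It follows that $\mathbb P_0$ concentrates, exponentially in $N^2$, near the minimizers of
$$\int s(\mu_x)-f_0v+\tfrac12t(v-b)^2 ,$$
where $v$ is the profile of $h/N$.

By convexity and the definition of $f_0$, every minimizer has $v=b$ and $s(\mu_x)=\sigma_0(p(x))$. By strict convexity, almost all ergodic components of $\mu_x$ have slope $p(x)$. Hence
$$\int\mu_x\big(|K_r\nabla\varphi-p(x)|^2\big)\,dx$$
decreases to zero along $r=3^j$. By Dini's theorem, it does so uniformly on the compact set of minimizers. Moreover $K_{s_N}\nabla\varphi=K_{s_N}K_r\nabla\varphi+O(r/s_N)$. So the convergences in (i)–(iii) hold under $\mathbb P_0$, and each fixed deviation has probability at most $e^{-cN^2}$.

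Next expand each term of $H_1$ to first order around $s=p(x)\cdot e/\ell$, and sum the linear terms by parts. This gives
$$H_1-N\langle f_1,h\rangle=\text{const}+\mathcal R+o(N)\|h\|_\infty ,$$
with a remainder satisfying
$$0\le\mathcal R\le CN^2\max_{|e|_\infty\le\ell}\big\|\big(\varphi(\cdot+e)-\varphi-p\cdot e\big)/\ell\big\|_2^2 .$$
For fixed $r$, the last norm is at most $C\|K_r\nabla\varphi-p\|_2+o(1)$. Thus $\mathcal R=o(N^2)$ in $\mathbb P_0$-probability. The measure in the statement therefore has density at most $e^{o(N^2)}$ with respect to $\mathbb P_0$ on each set $\{\|h\|_\infty\le CN\}$, and the exponential bounds carry over. ∎

**Lemma 2.2.** *In proving Theorem 1.2 we may assume that there are $r_N\to\infty$, $r_N=o(N)$, with the following property. For each fixed $T$, the function $H-\frac T2Q_{r_N}$ is submodular for all large $N$.*

*Proof.* If $\partial_s^2W>0$, take $r_N$ odd between $\ell/2$ and $\ell$. A pair of sites at distance at most $\ell$ interacts in $H_1$ through a potential with second derivative at least $c\ell^{-4}$. Its contribution to $TQ_{r_N}$ has second derivative at most $CTN^{-2}\ell^{-2}$, which is smaller.

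In the other case, Proposition 2.1(iii) lets us choose $r_N,\vartheta_N\to\infty$ so slowly that $\vartheta_Nr_N^2\le N$ and
$$\mathbf E\,\mathbb E\exp\big(\vartheta_N^2|Q_{r_N}-\mathbb EQ_{r_N}|\big)\le2 .$$
Replace $H$ by $H+\vartheta_NQ_{r_N}$, leaving $f$ unchanged. The new energy is translation invariant and has the required property, and Proposition 2.1 still applies.

The density of the old measure with respect to the new one tends to $1$ in $L^2$, in $\mathbf P$-probability. Under the new measure, the exponential moments of the centered linear statistics are tight, by Proposition 3.1 below. By Cauchy–Schwarz, the two measures then have the same centered log-Laplace transforms, up to an error tending to zero in probability. ∎

From now on we make this assumption and write $K=K_{r_N}$, $Q=Q_{r_N}$.

## 3. Averaging over the weights

Put
$$\Lambda_N(\psi)=\log\mathbb E\,e^{\langle h-\mathbb Eh,\psi\rangle}.$$
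This function is convex and nonnegative. Let $C_\chi(\psi,\zeta)$ be the covariance of $\langle h,\psi\rangle$ and $\langle h,\zeta\rangle$ after tilting by $\chi$. Every tilted measure satisfies the FKG lattice condition, so [FKG] gives
$$|C_\chi(\psi,\zeta)|\le C_\chi(|\psi|,|\zeta|)\le\|\psi\|_\infty\|\zeta\|_\infty\,C_\chi(1,1).\tag{3.1}$$

In particular, $\Lambda_N(\psi+\zeta)\ge\Lambda_N(\psi)+\Lambda_N(\zeta)$ when $\psi$ and $\zeta$ have the same constant sign. Splitting $\psi$ into its positive and negative parts and using convexity, we obtain
$$\sup_{\|\psi\|_\infty\le R}\Lambda_N(\psi)\le S_N(R):=\Lambda_N(2R)+\Lambda_N(-2R).\tag{3.2}$$
Consequently $\Lambda_N$ is $S_N(R+1)$-Lipschitz on this ball.

**Proposition 3.1.** *We have $\sup_N\mathbf ES_N(R)<\infty$. For every continuous function $\theta(a)$ and all $\chi,\psi,\zeta\in C(\mathbb T)$,*
$$\mathbf E[\theta\,C_\chi(\psi,\zeta)]\to\mathbf E[\theta\langle\psi,G\zeta\rangle],\qquad\mathbf E[\theta\,\Lambda_N(\psi)]\to\tfrac12\mathbf E[\theta\langle\psi,G\psi\rangle].\tag{3.3}$$
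*In the second limit, $\psi$ may depend continuously on $a$, and $\Lambda_N(\psi)$ may be replaced by $\Lambda_N(K\psi)$.*

*Proof.* Differentiating (1.1) gives
$$C_\chi(\psi,Lb_j)=\partial_{a_j}\,\mathbb E_\chi\langle h/N,\psi\rangle .$$
Multiply by a polynomial $\theta_j$ in finitely many coordinates of $a$, and integrate by parts in $a_j$. By Proposition 2.1(i),
$$\mathbf E[\theta_j\,C_\chi(\psi,Lb_j)]\to\mathbf E[\theta_j\langle\psi,b_j\rangle].\tag{3.4}$$
The left side is bounded uniformly in $N$ and in bounded $\chi$.

By Schauder's estimates, $G$ maps $C^1$ to $C^2$, continuously in $a$. The parameter space is compact and the $b_j$ have dense span. So every continuous map from the parameter space to $C(\mathbb T)$ is a uniform limit of finite sums $\sum_j\theta_jLb_j$.

One such sum is everywhere at least $1$. Then (3.4) and FKG bound $\mathbf EC_\chi(1,1)$, uniformly in $N$ and in bounded $\chi$. Approximating $\theta\zeta$ and using (3.1) now proves the first limit in (3.3).

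The identity
$$\Lambda_N(\psi)=\int_0^1(1-s)\,C_{s\psi}(\psi,\psi)\,ds$$
gives the second limit and the bound on $\mathbf ES_N$. The last assertions follow from the Lipschitz bound, a partition of unity in $a$, and the uniform convergence $K\psi\to\psi$. ∎

## 4. Lattice translations as shifts of the field

We observe the field through noise:
$$X=K(h-\mathbb Eh),\qquad y=X+T^{-1/2}\xi .$$
Here $\xi$ is an independent standard Gaussian vector for $\langle\cdot,\cdot\rangle$, and $T>0$ is fixed. Let $\rho$ be the density of $y$. The cost of a shift $w$ is the relative entropy
$$D_T(w)=\operatorname{Ent}\big(\operatorname{Law}(y+w)\,\big|\,\operatorname{Law}(y)\big)=\mathbb E\log\frac{\rho(y)}{\rho(y+w)} .$$
By data processing, $D_T(w)$ increases with $T$ and is at most $\frac T2\|w\|_2^2$.

**Proposition 4.1.** *Let $g=m\cdot p+k$ with $m\in\mathbb Z^2$ and $k\in\mathbb Z$. For every $T$,*
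$$\limsup_N\mathbf ED_T(g)\le\tfrac12\mathbf E\|g\|^2.$$

The proof relies on the following lemma.

**Lemma 4.2.** *Fix $a$, and take a sequence of $N$ along which $S_N(R)$ is bounded for every $R$. Consider the law of $y+g$, and the law of $y$ after tilting by $KLg$. Their total variation distance tends to zero.*

*Proof.* Write $\hat h=h-\mathbb Eh$. We first show that
$$\mathbb E\|\hat h\|_2^2=o(N).\tag{4.1}$$
Take odd $s\sim R\sqrt N$ and $r\sim N^{1/4}$. Since the increments of $\hat h$ are bounded,
$$\|\hat h-K_s\hat h\|_2\le Cr+Cs\|K_r\nabla\hat h\|_2 .$$
The right side has mean square $o(N)$, by Proposition 2.1(ii). Positivity of all covariances gives
$$\mathbb E\|K_s\hat h\|_2^2\le(N/s)^2\,C_0(1,1)=O(N/R^2).$$
Letting $R\to\infty$ proves (4.1).

The map $\varphi\mapsto\varphi(\cdot+m)+k$ preserves $H$. It sends $h$ to $h'=h(\cdot+m)+c_N$, where $c_N=u_N\cdot m+k$. Put $J=f+tb$, and denote translation by $m$ sites by a superscript. The logarithm of the density of $\operatorname{Law}(h')$ with respect to $\operatorname{Law}(h)$ is exactly
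$$\text{const}+\langle\zeta_N,\hat h\rangle-\tfrac12\langle t^m-t,\hat h^2\rangle,\tag{4.2}$$
where
$$\zeta_N=N(J^m-J)+c_Nt^m-(t^m-t)\,\mathbb Eh .$$
Write $\partial_m=m\cdot\nabla$. By Proposition 2.1(i), uniformly on the torus,
$$\zeta_N\to\partial_mf+t\,(\partial_mb+u\cdot m+k)=Lg .$$

The last term of (4.2) is $O(\|\hat h\|_2^2/N)$. By (4.1) it tends to zero in probability under $\operatorname{Law}(h')$. It does so also under the tilt by $\zeta_N$, whose density is bounded in $L^2$. These two probability measures are therefore proportional, up to a factor $1+o(1)$, on a set of probability $1-o(1)$ for both. So their total variation distance tends to zero. By (3.1) and (3.2), we may replace $\zeta_N$ by $KLg$.

Finally,
$$Kh'-Kh=K\big(\varphi(\cdot+m)-\varphi\big)+k .$$
By Proposition 2.1(ii), its distance to $g$ in $\|\cdot\|_2$ tends to zero in mean square. A displacement $w$ changes the law of the noise by at most $\sqrt T\|w\|_2$ in total variation. The lemma follows. ∎

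*Proof of Proposition 4.1.* Take a sequence as in the lemma, and apply the lemma to $-g$. Set
$$Z_1=e^{-\sqrt T\langle\xi,g\rangle-T\|g\|_2^2/2},\qquad Z_2=e^{-\langle X,Lg\rangle-\Lambda_N(-KLg)},\qquad Y_i=\mathbb E[Z_i\mid y].$$
The lemma says that $\mathbb E|Y_1-Y_2|\to0$. We have $\mathbb EY_i=1$, and $\mathbb EY_i^{-1}\le\mathbb EZ_i^{-1}$ is bounded. Hence $\log Y_1-\log Y_2\to0$ in $L^1$. By Jensen's inequality,
$$D_T(g)=-\mathbb E\log Y_1\le-\mathbb E\log Z_2+o(1)=\Lambda_N(-KLg)+o(1).$$

Given $\delta>0$, Proposition 3.1 provides constants $c_R$ such that, for every $N$, the event
$$\{S_N(R)\le c_R\text{ for all }R\in\mathbb N\}$$
has $\mathbf P$-probability at least $1-\delta$. As $D_T(g)$ is bounded, dominated convergence on these events gives
$$\mathbf E\big(D_T(g)-\Lambda_N(-KLg)\big)_+\to0 .$$
Now apply (3.3), noting that $\langle Lg,GLg\rangle=\|g\|^2$. ∎

## 5. Maxima and minima of shifts

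Let $\mathcal L$ be the countable family of functions on $\mathbb R^2$ obtained from the functions $p\mapsto m\cdot p+k$, with $m\in\mathbb Z^2$ and $k\in\mathbb Z$, by finitely many maxima and minima.

**Proposition 5.1.** *For every $\Phi\in\mathcal L$ and every $T$, the shift $w=\Phi(p)$ satisfies*
$$\limsup_N\mathbf ED_T(w)\le\tfrac12\mathbf E\|w\|^2 .\tag{5.1}$$

*Proof.* We first establish a matching lower bound. Let $w_n$ be mollifications of $w$, so that $\mathbf E\|w-w_n\|^2\to0$. Let $\nu_n$ be the law of $y$ reweighted by $e^{\langle y,Lw_n\rangle}$. Then
$$0\le\operatorname{Ent}\big(\operatorname{Law}(y+w)\,|\,\nu_n\big)=D_T(w)-\langle w,Lw_n\rangle+\Lambda_N(KLw_n)+\frac{\|Lw_n\|_2^2}{2T}.\tag{5.2}$$
Average over $a$ using (3.3). Let $N\to\infty$, then $T\to\infty$, then $n\to\infty$. For every $w=\Phi(p)$ with $\Phi\in\mathcal L$, we get
$$\lim_{T\to\infty}\liminf_N\mathbf ED_T(w)\ge\tfrac12\mathbf E\|w\|^2 .\tag{5.3}$$

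Next we show that $D_T$ is submodular. Since $\|Kh\|_2^2=\|h\|_2^2-Q$, the conditional law of $\varphi$ given $y$ has energy $H-\frac T2Q$ plus single-site terms. By Lemma 2.2 it satisfies FKG.

For distinct sites $x$ and $z$, the derivative $\partial_{y(x)}\partial_{y(z)}\log\rho$ is a positive multiple of the conditional covariance of $X(x)$ and $X(z)$. It is therefore nonnegative. Thus $\log\rho$ is supermodular, and
$$D_T(v\vee w)+D_T(v\wedge w)\le D_T(v)+D_T(w).$$
On the other hand, the limiting energy is local:
$$\|v\vee w\|^2+\|v\wedge w\|^2=\|v\|^2+\|w\|^2 .$$

Suppose that $v$ and $w$ satisfy (5.1) for all $T$. For $T'\ge T$,
$$\limsup_N\mathbf ED_T(v\vee w)\le\tfrac12\mathbf E\big(\|v\|^2+\|w\|^2\big)-\liminf_N\mathbf ED_{T'}(v\wedge w).$$
Letting $T'\to\infty$ and using (5.3) proves (5.1) for $v\vee w$. The same argument applies to $v\wedge w$. Induction, starting from Proposition 4.1, completes the proof. ∎

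## 6. An approximation lemma

The shifts obtained so far have integer coefficients. To remove this restriction we need many of them with very small energy.

**Lemma 6.1.** *Let $\Phi\in C_c^2(\mathbb R^2)$ and $c,\delta>0$. There are finitely many nonzero $E_i\in\mathcal L$, supported within distance $\delta$ of $\operatorname{supp}\Phi$, and real numbers $s_i$, such that*
$$\Big\|\Phi-\sum_is_iE_i\Big\|_{H^1}\le\delta,\qquad\sum_i\exp\big(-c/\|E_i\|_{H^1}^2\big)\le\delta .$$

*Proof.* Let $R$ be a large integer, and let $\mathcal F$ be the set of rationals with denominator at most $R$. Let $d(p)\le1/R$ be the sup-norm distance from $p$ to $\mathcal F^2$. The constants and exponents below do not depend on $R$.

**Localization.** Multiply $\Phi$ by logarithmic cutoffs around the finitely many points of $\mathcal F^2$ near its support. At an $H^1$-cost below $\delta/2$, the function then vanishes near $\mathcal F^2$. Its derivatives of order $j\le2$ are $O(d^{-j})$.

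Take a Whitney partition of unity for the complement of $\mathcal F^2$, and write the function as a finite sum $\sum_S\Phi_S$. We arrange the following. If the square $S$ has center $p^0$ and $d=d(p^0)$, then $\Phi_S$ is supported within distance $d/20$ of $p^0$, and $\|\Phi_S\|_{C^2}=O(d^{-2})$. There are $O(4^j)$ squares with $d\asymp2^{-j}$.

**A small integer affine function.** Fix $S$, and suppose by symmetry that $d=\operatorname{dist}(p_1^0,\mathcal F)$. Choose integers $1\le q\le R$ and $j$ minimizing $\gamma=|qp_1^0-j|$. Dirichlet's approximation theorem gives $\gamma\le1/R$. The definition of $d$ gives $qd\le\gamma\le Rd$. Hence
$$\gamma^2\le d .\tag{6.1}$$
Define two integer affine functions,
$$U(p)=\pm(qp_1-j),\qquad B(p)=Mp_2-\lfloor Mp_2^0\rfloor,\qquad M=\lceil q/\gamma\rceil,$$
with the sign chosen so that $U(p^0)=\gamma$. On $S'=\{|p-p^0|_\infty\le d/10\}$ we have $0.9\gamma\le U\le1.1\gamma$ and $|B|\le2$.

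The projective map $z=(1/U,\,B/U)$ is injective on $\{U>0\}$. Its differential is
$$\nabla z_1=\mp\frac q{U^2}e_1,\qquad\nabla z_2=\frac MUe_2\mp\frac{Bq}{U^2}e_1 .$$
On $S'$, this is $\omega=q/\gamma^2\in[1,d^{-2}]$ times a matrix that is bounded and has bounded inverse. The second derivatives of $z$ and of its inverse are bounded by fixed powers of $1/d$.

**The tents.** For integers $n\ge1$, $i$ and $l$, put
$$\alpha_1=n-iU,\qquad\alpha_2=nB-lU,\qquad\alpha_3=\alpha_1-\alpha_2,$$
and
$$E_{il}=\Big(\min_{\pm,\ 1\le k\le3}(U\pm\alpha_k)\Big)_+\in\mathcal L .$$
This function vanishes on $\{U\le0\}$. On $\{U>0\}$ it equals $U$ times the piecewise linear nodal function of the vertex $(i,l)/n$, for the standard triangulation of mesh $1/n$ in the coordinates $z$.

Interpolate $\Phi_S/U$ linearly on this triangulation, and multiply the result by $U$. Take $n=\lceil d^{-k_0}\rceil$, with $k_0$ a sufficiently large fixed exponent. We obtain a real combination of at most $d^{-k_1}$ tents, all supported in $S'$, which is within $d^3$ of $\Phi_S$ in $H^1$.

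Each tent has height $O(\gamma)$, gradient $O(\gamma n\omega)$, and support of area $O((n\omega)^{-2})$. By (6.1),
$$\|E_{il}\|_{H^1}^2\le C\gamma^2\le Cd .$$

**Summation.** The total interpolation error is $O\big(\sum_S d^3\big)=O(1/R)$. The exponential sum is at most
$$C\sum_{2^j\ge R/2}2^{j(k_1+2)}\exp(-c'2^j).$$
Both tend to zero as $R\to\infty$. ∎

## 7. From integer shifts to real shifts

**Limits.** By (3.2) and Proposition 3.1, the values of $\Lambda_N$ on a countable dense subset of $C(\mathbb T)$ are tight. So are its Lipschitz constants on balls. Along a subsequence, $(a,\Lambda_N)$ thus converges in law to a pair $(a,\Lambda)$, with convergence uniform on compact sets of test functions.

On each finite-dimensional subspace, $\Lambda$ is the log-Laplace transform of a centered probability measure. Its second derivatives, still denoted $C_\chi$, are the limits of the previous ones and satisfy (3.1).

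Write $\mathbf E_a$ for conditional expectation given $a$. By (3.3), Fatou's lemma and separability, the following hold for almost every $a$ and all continuous test functions:
$$\mathbf E_a\Lambda(\psi)\le\tfrac12\langle\psi,G\psi\rangle,\qquad\mathbf E_aC_\chi(|\psi|,|\zeta|)\le\langle|\psi|,G|\zeta|\rangle .\tag{7.1}$$

Put $\lambda(v)=\Lambda(Lv)$. For $0<\theta\le1$, convexity and nonnegativity give $\lambda(v+w)\le\lambda(v)+\theta\lambda(v+w/\theta)$. Taking $\theta=\|w\|\le1$ and using (7.1), we find
$$\mathbf E_a|\lambda(v+w)-\lambda(v)|\le\|w\|\,(\|v\|+2)^2 .\tag{7.2}$$
So $\lambda$ extends to $H^1(\mathbb T)$ as an $L^1$-continuous random function. On each finite-dimensional subspace it again has a version that is a centered log-Laplace transform. Its deviation from the Gaussian is
$$\varrho(v)=\lambda(v)-\tfrac12\|v\|^2 .$$

**Proposition 7.1.** *For almost every $a$ the following holds. Let $\Phi\in C_c^2(\mathbb R^2)$ be supported in the set of regular values of $p$, and put $w=\Phi(p)$. Then almost surely, for all $\psi\in C(\mathbb T)$ and $s\in\mathbb R$,*
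$$\Lambda(\psi+sLw)=\Lambda(\psi)+s\langle\psi,w\rangle+\tfrac12s^2\|w\|^2 .\tag{7.3}$$

We need two lemmas.

**Lemma 7.2.** *For almost every $a$, every $e=E(p)$ with $E\in\mathcal L$, and every $v\in H^1$, almost surely*
$$\varrho(v+e)=\varrho(v)+\varrho(e).$$

*Proof.* Use (5.2) with $w=e$. By Propositions 3.1 and 5.1,
$$\limsup_N\mathbf E\operatorname{Ent}\big(\operatorname{Law}(y+e)\,|\,\nu_n\big)\le\tfrac12\mathbf E\|e-e_n\|^2+\frac{\mathbf E\|Le_n\|_2^2}{2T}.$$
Choose $T=T_n\to\infty$ so that the right side tends to zero. By Pinsker's inequality, the total variation distance between the two measures tends to zero in $\mathbf P$-probability, as $N\to\infty$ and then $n\to\infty$.

Fix $\psi\in C(\mathbb T)$. The expectations of $e^{\langle y,\psi\rangle}$ under the two measures have the logarithms
$$\Lambda_N(K\psi)+\langle e,\psi\rangle+\frac{\|\psi\|_2^2}{2T}$$
and
$$\Lambda_N\big(K(\psi+Le_n)\big)-\Lambda_N(KLe_n)+\frac{\|\psi\|_2^2+2\langle\psi,Le_n\rangle}{2T}.$$
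By (3.3), these quantities are tight in the iterated limit, because $\mathbf E\|e_n\|^2$ is bounded. The same is true with $2\psi$ in place of $\psi$. By Cauchy–Schwarz, their difference therefore tends to zero in probability.

With $v=G\psi$, and using (7.2), we obtain
$$\lambda(v+e)=\lambda(v)+\lambda(e)+(v,e).$$
This is the assertion for a countable dense set of $v$. It extends to all $v$ by (7.2). ∎

**Lemma 7.3.** *If in addition $0<\|e\|\le1$, then almost surely, for all real $s$,*
$$|\varrho(v+se)-\varrho(v)-s\varrho(e)|\le\exp(-1/\|e\|^2).$$

*Proof.* Let $P(s)$ be the exponential of the expression inside the absolute value. Then $P(0)=1$, and $P$ has period $1$ by Lemma 7.2.

The function $P$ is a Laplace transform multiplied by $e^{-s^2\|e\|^2/2}$ and by the exponential of a real affine function of $s$. Hence it is entire, and
$$|P(s+i\eta)|\le P(s)\,e^{\eta^2\|e\|^2/2}.$$
In the integral for the $k$-th Fourier coefficient $c_k$, move the contour by $2\pi|k|/\|e\|^2$ in the appropriate direction. This gives
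$$|c_k|\le c_0\exp(-2\pi^2k^2/\|e\|^2).$$
Thus $|P/c_0-1|\le3\exp(-2\pi^2/\|e\|^2)$ on the real line. Since $P(0)=1$, the bound follows. ∎

*Proof of Proposition 7.1.* Choose a compact neighbourhood of $\operatorname{supp}\Phi$ consisting of regular values. Over it, $p$ has boundedly many sheets and its Jacobian is bounded away from zero. So $\|\Psi(p)\|\le C\|\Psi\|_{H^1}$ for all $\Psi$ supported there.

For small $\delta$, Lemma 6.1 then gives $w'=\sum s_ie_i$, with $e_i=E_i(p)$, such that
$$\|w-w'\|\le\delta,\qquad\sum_i\exp(-1/\|e_i\|^2)\le\delta .$$
Applying Lemma 7.3 to one term at a time yields
$$\Big|\varrho(v+w')-\varrho(v)-\sum_is_i\varrho(e_i)\Big|\le\delta .$$
Subtract the same estimate for $v=0$, and let $\delta\to0$ using (7.2). We get $\varrho(v+w)=\varrho(v)+\varrho(w)$ almost surely.

This applies to every real multiple of $w$, so $s\mapsto\varrho(sw)$ is linear. Its derivative at $0$ vanishes, since the underlying measure is centered. Hence $\varrho(v+sw)=\varrho(v)$, which is (7.3). ∎

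## 8. Separating the sheets of the slope map

Proposition 7.1 concerns functions of the slope. Such a function takes the same value at a point of $\Omega$ and at distant points of equal slope. The wall decouples these points.

*Proof of Theorem 1.2.* Take any subsequential limit as in Section 7, and condition on $a$.

Let $w_1\in C_c^\infty(\Omega)$. By admissibility, there is a $\Phi$ as in Proposition 7.1 with
$$\Phi(p)=w_1+w_2,$$
where $w_2$ vanishes on a neighbourhood of $\overline\Omega$. Put $\psi_1=Lw_1$ and $\zeta=Lw_2$. The functions $w_1$, $w_2$ and $\psi_1$ do not depend on $\kappa$, and $\|\zeta\|_\infty\le C\kappa$.

Apply (7.3) at $\psi=\theta\psi_1$, and take the mixed derivative in $\theta$ and $s$ at $s=0$. This gives
$$C_{\theta\psi_1}(\psi_1,\psi_1)=\|w_1\|^2-C_{\theta\psi_1}(\psi_1,\zeta).$$
Integrate against $(1-\theta)\,d\theta$ over $[0,1]$, and use (3.1) and (7.1):
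$$\mathbf E_a\Big|\Lambda(\psi_1)-\tfrac12\|w_1\|^2\Big|\le\tfrac12\langle|\zeta|,G|\psi_1|\rangle .\tag{8.1}$$

The function $z=G|\psi_1|$ is bounded in $L^2$ uniformly in $\kappa\ge1$, and solves $Lz=0$ outside $\overline\Omega$. For a smooth cutoff $\eta$ supported there, testing the equation against $\eta^2z$ gives
$$\kappa\int\tau\eta^2z^2\le\int z^2\,\nabla\eta\cdot A\nabla\eta .$$
Three nested cutoffs yield $\int_{\operatorname{supp}w_2}z^2\le C\kappa^{-3}$. So the right side of (8.1) is $O(\kappa^{-1/2})$.

Finally, for $\chi\in C_c(\Omega)$ we have
$$\langle\chi,G\chi\rangle=\sup_{v\in H^1}\big(2\langle\chi,v\rangle-\|v\|^2\big).$$
As $\kappa\to\infty$, this decreases to $\langle\chi,G_\Omega\chi\rangle$. Here we use that, for a Lipschitz domain, the $H^1$ functions vanishing outside $\overline\Omega$ form $H_0^1(\Omega)$.

Given $\psi\in C_c(\Omega)$, apply this to $\chi=\psi-\psi_1$. It shows that
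$$\|G\psi-w_1\|\longrightarrow\|G_\Omega\psi-w_1\|\qquad(\kappa\to\infty).$$
The limit is arbitrarily small for a suitable $w_1$ from a countable dense subset of $H^1_0(\Omega)$ contained in $C_c^\infty(\Omega)$. Combining (7.2) and (8.1), we obtain
$$\mathbf E_a\Big|\Lambda(\psi)-\tfrac12\langle\psi,G_\Omega\psi\rangle\Big|\le\varepsilon_\kappa(a).$$
The bound $\varepsilon_\kappa(a)$ does not depend on the subsequence, and it tends to zero as $\kappa\to\infty$ for every $a$. By Markov's inequality, the upper limit over $N$ in Theorem 1.2 is at most $\mathbf E\min(1,\varepsilon_\kappa/\delta)$. This tends to zero by dominated convergence. ∎

## References

[ADHLM] E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, *Conformal invariance of the six-vertex model's height function*, arXiv:2610.07454.

[AJvM] M. Adler, K. Johansson, P. van Moerbeke, *Tilings of non-convex polygons, skew-Young tableaux and determinantal processes*, arXiv:1609.06995.

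[AW] M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990).

[BBD] R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, Probab. Surveys 21 (2024).

[BG] A. Bufetov, V. Gorin, *Fluctuations of particle systems determined by Schur generating functions*, arXiv:1604.01110.

[BGG] G. Borot, V. Gorin, A. Guionnet, *Macroscopic asymptotics in discrete beta-ensembles and random tilings*, arXiv:2601.16377.

[BPR] R. Bauerschmidt, J. Park, P.-F. Rodriguez, *The discrete Gaussian model, I and II*, Ann. Probab. 52 (2024).

[CKP] H. Cohn, R. Kenyon, J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001).

[dGKW] J. de Gier, R. Kenyon, S. Watson, *Limit shapes for the asymmetric five vertex model*, Comm. Math. Phys. 385 (2021).

[DKLM] H. Duminil-Copin, K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.

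[FKG] C. Fortuin, P. Kasteleyn, J. Ginibre, *Correlation inequalities on some partially ordered sets*, Comm. Math. Phys. 22 (1971).

[GMT] A. Giuliani, V. Mastropietro, F. Toninelli, *Non-integrable dimers: universal fluctuations of tilted height profiles*, Comm. Math. Phys. 377 (2020).

[H] J. Huang, *Height fluctuations of lozenge tilings of polygons*, arXiv:2609.04789.

[K] R. Kenyon, *Height fluctuations in the honeycomb dimer model*, Comm. Math. Phys. 281 (2008).

[KO] R. Kenyon, A. Okounkov, *Limit shapes and the complex Burgers equation*, Acta Math. 199 (2007).

[Ko] W. Kohn, *Cyclotron resonance and de Haas–van Alphen oscillations of an interacting electron gas*, Phys. Rev. 123 (1961).

[LL] B. Laslier, E. Lubetzky, *GFF for 3D Ising interfaces in three moves of Tetris*, arXiv:2611.16943.

[LT] P. Lammers, M. Tassy, *Macroscopic behavior of Lipschitz random surfaces*, Probab. Math. Phys. 5 (2024), 177–267.

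[O1] OpenAI, *The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$*, preprint (2026), github.com/openai/math.

[O2] OpenAI, *Gaussian free-field limits of weighted integer Lipschitz heights*, preprint (2026), github.com/openai/math.

[P] L. Petrov, *Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field*, Ann. Probab. 43 (2015).

[S] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).
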